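# THE LIMIT LAW FOR MATCHING WITH GAPS BETWEEN TWO RANDOM SEQUENCES

Claude

*Autonomous unpublished manuscript*

We study the optimal alignment score of two independent i.i.d. sequences, the basic example being the length of the longest common subsequence. Up to an error $o(\sqrt n)$ in $L^2$, the score equals its linear term $\gamma n$ plus an additive functional of each sequence. Hence it is asymptotically normal around $\gamma n$, its variance divided by $n$ converges, and its mean is $\gamma n-o(\sqrt n)$. No hypothesis on the variance or on the curvature of the limit shape is needed. We also prove that the limit shape is differentiable, and we apply the results to local alignment in the linear phase and at the phase transition.

**1. Introduction.** The significance of an alignment is judged against the score that two unrelated sequences would achieve. When only shifts are allowed, this score has order $\log n$. Dembo, Karlin and Zeitouni [9] obtained its limit law for i.i.d. letters. Collet, Giardinà and Redig [7] treated exact matches between Gibbsian sequences and expressed the constant in front of $\log n$ through the pressure. In practice gaps are allowed as well, and Arratia and Waterman [4] showed that this creates a phase transition: the score is logarithmic when gaps are expensive and linear when they are cheap. Our subject is the distribution of the score in the linear regime.

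The basic example is the length $LC_n$ of the longest common subsequence of two random words of length $n$. Chvátal and Sankoff [6] proved that $\mathbb E LC_n/n$ converges to a constant $\gamma$. Alexander [2] proved that $\mathbb E LC_n\ge\gamma n-C\sqrt{n\log n}$, and to our knowledge this order has not been improved. The variance is at most linear [17]. Waterman [18] conjectured that it is linear, which is proved for strongly biased letters in [11, 13]. Assuming a linear lower bound on the variance, Houdré and Işlak [10] give a central limit theorem for $LC_n$, centered by its mean and scaled by its standard deviation. That statement does not give a limit for the variance divided by $n$, nor does it allow centering at $\gamma n$. Bukh and Cox [5] list the rate of convergence and the fluctuations among three open problems on $LC_n$.

We prove that there are additive functionals $\phi$ and $\psi$ with

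$$LC_n=\gamma n+\phi(X_1\cdots X_n)+\psi(Y_1\cdots Y_n)+o(\sqrt n)\qquad\text{in }L^2.$$

Thus, on the scale $\sqrt n$, the two sequences do not interact. In particular, for some $\sigma\ge0$,

$$\frac{LC_n-\gamma n}{\sqrt n}\Longrightarrow\mathcal N(0,\sigma^2),\qquad \frac{\operatorname{Var}LC_n}{n}\to\sigma^2,\qquad \mathbb E LC_n=\gamma n-o(\sqrt n).$$

Theorem 7.1 covers two different letter distributions, unequal lengths, and all scoring matrices in which a letter scores strictly best against itself. Letters are independent throughout, and the gap penalty is linear. We do not prove that $\sigma>0$ in all cases. Positivity holds in the cases of [11, 13], and whenever the letter distributions are not a critical point of $\gamma$ (Corollary 7.2).

A corner of the limit shape can produce a non-Gaussian limit, as happens when one word is periodic [5]. We therefore first exclude corners. Differentiability was recently proved for planar first- and last-passage models with independent weights [12, 16]. Here each letter affects a whole row or column of weights, so those results do not apply.

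We then study the change in the score when a word is inserted at a random place. This change is asymptotically an additive functional of the inserted word. A priori the functional could be random, like the magnetization at a first-order transition, and the main work is to show that it is unique. The argument is inspired by Aizenman and Wehr [1]. Each possible functional gives an upper bound on the scores of blocks, and two different bounds cannot both be nearly attained along an optimal alignment.

Section 2 contains the definitions. Section 3 removes the logarithm from Alexander's bound, and Section 4 proves differentiability. Sections 5 and 6 construct the additive functional and prove its uniqueness. Section 7 gives the limit theorem and its consequences.

**2. Definitions and preliminaries.** Let $\mathcal A$ be a finite alphabet with at least two letters. Let $X=(X_i)_{i\in\mathbb Z}$ and $Y=(Y_j)_{j\in\mathbb Z}$ be independent i.i.d. sequences whose laws $\mu,\nu$ charge every letter. For a real interval $I$, $X_I$ is the word formed by the letters with index in $I$. The symbol $\mathbb E_x$ denotes the average over a word $x$ of a given length with i.i.d. letters of law $\mu$. Constants $c,C>0$ may change from line to line.

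2.1. *Alignment scores.* Fix $s:\mathcal A^2\to[0,1]$ such that

$$s(a,b)<\min\{s(a,a),s(b,b)\}\qquad\text{for }a\ne b.\tag{2.1}$$

DEFINITION 2.1. The score $S(x,y)$ of two words is the maximum of $\sum_k s(x_{i_k},y_{j_k})$ over $i_1<i_2<\cdots$ and $j_1<j_2<\cdots$.

The choice $s(a,b)=\mathbb 1\{a=b\}$ gives the longest common subsequence. A substitution matrix $s_0$ with a penalty $\alpha$ per unaligned letter gives the score $S(x,y)-\alpha(|x|+|y|)$ with $s=(s_0+2\alpha)_+$. After rescaling, this includes the edit distance.

2.2. *Paths.* For $z\le z'$ in $\mathbb R^2$ put $S(z,z')=S(X_{(z_1,z_1']},Y_{(z_2,z_2']})$ and $S(v)=S(0,v)$. This is the largest weight of a path with steps $e_1,e_2,e_1+e_2$, where the diagonal step into $(i,j)$ weighs $s(X_i,Y_j)$ and the other steps weigh zero. Optimal paths are called geodesics. Passing between real and integer points causes errors $O(1)$.

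We have $S(z,z'')\ge S(z,z')+S(z',z'')$, with equality when $z'$ is on a geodesic. If $z'$ is north-west of $z$ and $v'$ is north-west of $v$, exchanging the tails of two crossing paths gives

$$S(z,v')+S(z',v)\le S(z,v)+S(z',v').\tag{2.2}$$

Taking expectations shows that $i\mapsto\mathbb ES((i,n-i))$ is concave, and that $m\mapsto \mathbb ES(X_{(0,m]},y)$ is concave for each word $y$.

For $v\in\mathbb R_+^2$ write $|v|=v_1+v_2$. The *limit shape* $\gamma(v)=\lim_n\mathbb ES(nv)/n$ is concave and homogeneous, with slopes in $[0,1]$. It satisfies $\mathbb ES(v)\le\gamma(v)\le\min(v_1,v_2)$.

If a function $f$ of $n$ independent letters changes by at most 1 when one letter is changed, then [15]

$$\mathbb P(|f-\mathbb Ef|\ge t\sqrt n)\le2e^{-2t^2}.\tag{2.3}$$

2.3. *Additive functionals.* Write $f=\sum_Af_A$ for the Hoeffding decomposition of a function of $X$. Under the hypothesis of (2.3), $\sum_{A\ni i}\mathbb Ef_A^2\le1$ for each $i$.

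DEFINITION 2.2. Let $\mathcal H$ be the space of functions $\phi$ on words with the following properties: $\phi(\varnothing)=0$; $\phi$ changes by a bounded amount when a letter is inserted, deleted or replaced; and $\mathbb E_a\phi(ax)=\mathbb E_a\phi(xa)=\phi(x)$ for a random letter $a$.

For $\phi\in\mathcal H$, the component $\phi_A$ of $\phi(X_I)$ does not depend on the interval $I\supset A$. Put $\|\phi\|^2=\sum_{\min A=0}\mathbb E\phi_A^2$. This norm makes $\mathcal H$ separable, and convergence in norm implies pointwise convergence.

2.4. *Two lemmas.*

LEMMA 2.3. *For $\phi\in\mathcal H$, $\phi(X_{(0,m]})$ is a martingale with bounded increments which satisfies the invariance principle with variance $\|\phi\|^2$. Moreover, uniformly in $m\le n$,*

$$\mathbb E\big[\phi(X_{(0,n]})-\phi(X_{(0,m]})-\phi(X_{(m,n]})\big]^2=o(n).$$

PROOF. The martingale property is part of the definition. The components with $\operatorname{diam}A\le r$ form a sum of stationary $r$-dependent variables, up to bounded boundary terms, and for this sum both claims are classical. The other components form a martingale with variance at most $n\,o_r(1)$. Doob's inequality completes the proof. □

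LEMMA 2.4. *Let $f_n$ be random functions of $X_{(0,n]}$, chosen independently of $X$, which change by at most $2$ when a letter is changed. Put*

$$q_n(r,L)=\frac1n\sum_{i=0}^{n-1}\sum_A\mathbb E(f_n)_A^2,$$

*where the inner sum is over those $A$ for which $A\cap(i-L,i+r+L]$ is a nonempty subset of $(i,i+r]$. If $\lim_L\limsup_nq_n(r,L)=0$ for every $r$, then $\mathbb E\operatorname{Var}_Xf_n=o(n)$.*

PROOF. Fix $d$. Sets with more than $d$ elements contribute at most $4n/d$. Put $r_1=1$ and $r_{k+1}=r_k+L_k$, where $\limsup_nq_n(r_k,L_k)\le d^{-2}$. A nonempty set $A$ with $|A|\le d$ and $\min A=i+1$ misses one of the intervals $(i+r_k,i+r_{k+1}]$, $k\le d$. It is then counted in $q_n(r_k,L_k)$. Hence $\limsup n^{-1}\mathbb E\operatorname{Var}_Xf_n\le5/d$. □

**3. The average score.** We begin with a bound which holds in all directions.

THEOREM 3.1. *There is an absolute constant $C$ such that $\mathbb ES(v)\ge\gamma(v)-C\sqrt{|v|}$ for all $v\in\mathbb N^2$.*

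The logarithm in [2] comes from counting the endpoints of blocks. We round these endpoints to a coarse lattice adapted to $\gamma$. Coarse-graining is used for a similar purpose in [3], for polymers with independent weights. Put

$$\beta(n)=1+\max_{1\le|v|\le n}\frac{\gamma(v)-\mathbb ES(v)}{\sqrt{|v|}}.$$

Given linearly independent $p,q\in\mathbb R_+^2$, let $z^-$ be the point of $\mathbb Zp+\mathbb Zq$ with $z\in z^-+[0,1)p+(0,1]q$, and let $z^+=z^-+p+q$. Let $|\cdot|_{pq}$ be the $\ell^1$ norm in the basis $p,q$. For a linear form $L$ with bounded coefficients, write $S_L(z,z')=S(z,z')-L(z'-z)$, and put

$$B(a)=\sup_{z:\,z^-=a}\max\{-S_L(z^-,z),-S_L(z,z^+)\}.$$

Superadditivity gives

$$S_L(z,z')\le S_L(z^-,z'^+)+B(z^-)+B(z'^-).\tag{3.1}$$

LEMMA 3.2. *Let $n\ge1$ and $|p|,|q|\le n$, and suppose $L-\gamma\le\sqrt n$ at $p$ and at $q$. Then $\mathbb EB(a)\le C\beta(2n)\sqrt n$.*

PROOF. Go from $z^-$ to $z$ by following the binary expansions of the two coordinates of $z-z^-$ in the basis $p,q$. The $r$th step lies in $2^{-r}\{0,p,q,p+q\}$, and there are at most $4^r$ choices for this step and its starting point. For $2^r\le n$, (2.3) bounds the expected maximum of $-S_L$ over these choices by $C(\beta(2n)+\sqrt r)\sqrt{2^{-r}n}$. This is summable in $r$, and the remaining steps contribute $O(1)$. The passage from $z$ to $z^+$ is symmetric. □

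Now let $L\ge\gamma$, and put $u=L-\gamma$. Let $T(v)$ be either $|v|$ or $v_2$; in the second case assume $|v|\le C(T(v)+u(v))$. Suppose that $u(e)=0$ and $T(e)=1$. For integers $k\ge2$ and $n\ge k^2$, let $p,q$ be the endpoints of the segment

$$\{v\in\mathbb R^2_+:\ T(v)=n/k^2,\ u(v)\le\sqrt n/k^2\}.$$

Put $n'=(1-2k^{-2})n$. On a geodesic from $z_0=0$ to $z_k=kn'e$, choose points $z_l$ with $T(z_l)=ln'$. The rounded increments $v_l=z_{l+1}^+-z_l^-$ satisfy $T(v_l)=n$.

LEMMA 3.3. *Write $\beta=\beta(Ckn)$. With probability at least $0.9$, for all $l$:*

1. $\sum_lS_L(z_l,z_{l+1})\ge-C\beta\sqrt{kn}$;
2. $|z_l^-|_{pq}\le(k\beta)^C$ *and* $u(v_l)\le(k\beta)^C\sqrt n$;
3. $S_L(z_l,z_{l+1})\le S_L(z_l^-,z_{l+1}^+)+C(\beta+\log k)\sqrt n/k$.

PROOF. Statement 1 follows from (2.3). By Lemma 3.2, (2.3) and a union bound, we may also assume that

$$B(a)\le C\big(\beta+\log(2+|a|_{pq})\big)\sqrt n/k,$$

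$$S_L(a,a')\le-\tfrac12u(a'-a)+C\sqrt n\log(2+|a|_{pq}+|a'|_{pq})$$

for all lattice points $a\le a'$ with $T(a'-a)=n$. Let $R=2+\max_l|z_l^-|_{pq}$. Statement 1 and (3.1) give $\sum_lu(v_l)\le Ck\sqrt n(\beta+\log R)$. Convexity of $u$ gives $|v_l|_{pq}\le Ck^2(1+u(v_l)/\sqrt n)$. Thus $R\le Ck^3(\beta+\log R)$, and statements 2 and 3 follow. □

PROOF OF THEOREM 3.1. Let $|v|=n$. By concavity on the antidiagonal, there is a linear form $L_0$ with bounded coefficients such that $\mathbb ES(v')\le L_0(v')$ for all integer $v'$ with $|v'|=n$, with equality at $v$. Put

$$b=\max_{v'\in\mathbb R_+^2,\,|v'|=n}(\gamma-L_0)(v'),\qquad L=L_0+b|\cdot|/n.\tag{3.2}$$

Then $b\ge\gamma(v)-\mathbb ES(v)$, and $L\ge\gamma$ with equality in some direction $e$. Every block of length $n$ has $\mathbb ES_L\le-b+C$.

Cut a geodesic from $0$ to $kne$ into $k$ blocks of length $n+O(1)$. There are at most $(Cn)^k$ possible sets of cut points. Applying (2.3) and letting $k\to\infty$ gives Alexander's bound $\beta(n)\le C\sqrt{\log 2n}$.

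Next use Lemma 3.3 with $T=|\cdot|$. Only $(k\beta)^C$ rounded blocks can occur, so (2.3) gives

$$b/\sqrt n\le C\beta(Ckn)/\sqrt k+C\sqrt{\log(k\beta(Ckn))}.$$

For a fixed large $k$ this yields $\beta(n)\le\frac12\beta(Ckn)+C$. Iterating and using the previous bound, we find that $\beta$ is bounded. Note that also $b\le C\sqrt n$. □

**4. Differentiability of the limit shape.**

THEOREM 4.1. *The function $\gamma$ is continuously differentiable on $(0,\infty)^2$.*

By concavity it suffices to exclude corners. Suppose throughout this section that $\gamma$ has two supporting linear forms $L_a(v)=g_av_1+\theta_av_2$, $a=1,2$, at a point $(1,\rho)$. We choose them in the relative interior of the set of supporting forms. Their coefficients then lie in $(0,1]$, and we may assume $\kappa=\theta_2-\theta_1>0$.

4.1. *Level lines.* The following averaging construction is modeled on that of Busemann functions in [8]. The *past* of $(i,j)$ consists of $X_{(-\infty,i]}$ and $Y_{(-\infty,j]}$.

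LEMMA 4.2. *There are random functions $H_1,H_2$ on $\mathbb Z^2$, vanishing at $0$, whose increments $H_a(z,z')=H_a(z')-H_a(z)$ are shift-covariant functions of $(X,Y)$, such that:*

1. *Increments along $e_1$ and $e_2$ lie in $[0,1]$, and $\mathbb EH_a=L_a$.*
2. *If $z\le z'$, then $H_a(z,z')\ge S(z,z')$, and $H_a(z,z')$ depends only on the past of $z'$.*
3. *If $X_i=Y_j$, the increment along the diagonal step into $(i,j)$ is $s(X_i,X_i)$.*
4. *$D=H_2-H_1$ is nonincreasing in the first coordinate and nondecreasing in the second.*

PROOF. Put $H_a^m(i,j)=\max_{j_0\le j}[\theta_aj_0+S((-m,j_0),(i,j))]$. Its increments along $e_1,e_2$ lie in $[0,1]$, the vertical ones have mean $\theta_a$, and property 2 holds. Moreover,

$$H_a^m(0)/m\to\max_t[\gamma(1,t)-\theta_at]=g_a\qquad\text{in }L^1.$$

By (2.1), $S(xb,yb)=S(x,y)+s(b,b)$ for every letter $b$. So property 3 holds unless the maximum is attained at $j_0=j$. The probability of this exception tends to zero because $g_a>0$.

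Let $z'$ be north-west of $z$, and let $j_2,j_1$ be optimal starting heights for $H^m_2(z)$ and $H^m_1(z')$. If $j_1\le j_2$, apply (2.2); otherwise exchange $\theta_1$ and $\theta_2$. In both cases $H^m_2(z)+H^m_1(z')\le H^m_2(z')+H^m_1(z)$, which is property 4.

Finally, take a subsequential weak $L^2$ limit of the Cesàro averages in $m$ of all the increments. The limit is covariant and has the stated properties. □

By the ergodic theorem $H_a(he_2)/h$ converges to $\mathbb E[H_a(e_2)\mid X]$. This limit is invariant under the shift of $X$, since horizontal increments are bounded. Hence

$$H_a(he_2)/h\to\theta_a\qquad\text{a.s. as }|h|\to\infty.\tag{4.1}$$

Define the *cost* $V=H_1+H_2-2S$ of a pair $z\le z'$. It is additive along geodesics, and by Lemma 4.2 and Theorem 3.1,

$$V(z,z')\ge|D(z')-D(z)|,\qquad \mathbb EV(0,(n,\lfloor\rho n\rfloor))\le C\sqrt n.\tag{4.2}$$

The line of level $\lambda$ is $r_i(\lambda)=\min\{j:D(i,j)>\lambda\}$, which is nondecreasing in $i$. Take $\lambda$ uniform on $[0,\Lambda]$ and let $\Lambda\to\infty$. By (4.1), the configuration seen from $(i,r_i(\lambda))$, together with the overshoot $D(i,r_i)-\lambda\in(0,1]$, converges in total variation. The limit $\hat{\mathbb P}$ is obtained by weighting $\mathbb P$ by $(D(0)-D(-e_2))/\kappa$ and taking the overshoot uniform below $D(0)-D(-e_2)$. It has the following properties.

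- It does not depend on $i$ and is unchanged when a constant is added to $\lambda$.
- The letters seen from a point of a level line have law at most $\kappa^{-1}\mathbb P$. By (4.1) and (4.2), $(r_n-r_0)/n\to\rho$ in probability.
- Given the past of $(i,r_i)$, the remaining letters have their original law, by property 2.

Under $\hat{\mathbb P}$ put

$$U(i,n,\lambda)=\min_{j\le j'}\big[\,|D(i,j)-\lambda|+V((i,j),(i+n,j'))\,\big],\qquad U_n=U(0,n,\lambda).$$

By (4.2),

$$\hat{\mathbb E}U_n\le C\sqrt n.\tag{4.3}$$

4.2. *Growth of the cost.* We show first that $U_n$ is unbounded, and then that it grows too fast for (4.3).

LEMMA 4.3. *$U_n\to\infty$ in probability.*

PROOF. Fix $R,\eta>0$. For a column $i$ let $j=r_i(\lambda+R)$. Choose $d$ so large that, with probability at least $1-\eta$, we have $D(i,j-d)<\lambda-R$ and the word $\omega=Y_{(j-d,j]}$ differs from all its nontrivial cyclic rotations. Call $i$ a *trap* if in addition

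$$X_{(i,i+qd]}=Y_{(j,j+qd]}=\omega^q.$$

The diagonals starting at $(i,j-d)$ and $(i,j)$ then pair equal letters for $qd$ steps. By property 3, $D$ is constant along each of them.

Suppose there is a trap at some $0\le i\le n-qd$, and $U_n\le R$. The geodesic realizing $U_n$ has $|D-\lambda|\le R$ throughout, so it stays strictly between the two diagonals. In each of the $q$ periods it therefore makes a horizontal step, a vertical step or a mismatch. Its vertical steps outnumber its horizontal steps by at most $d$. Hence at least $(q-d)/2$ letters of $X_{(i,i+qd]}$ are not paired with an equal letter.

By (2.1), the score of this part of the geodesic is at most $\sum_ms(X_m,X_m)-c(q-d)$, the sum being over $(i,i+qd]$. Each $H_a$ increases along it by at least $\sum_ms(X_m,X_m)-d$. For large $q$ the cost exceeds $R$. So a trap forces $U_n>R$.

Try the columns $i=ln_0$, $1\le l\le k$. Here $n_0\ge qd$ is so large that the line of level $\lambda+R$ rises by at least $qd$ between columns $i-n_0$ and $i$ with probability at least $1-\eta$. With probability at least $1-4\eta$, half of the trials satisfy this condition and the conditions on $d$. At each such trial, the outcomes of the earlier trials belong to the past, and a trap occurs with conditional probability at least some $p_0>0$. Thus $\limsup_n\hat{\mathbb P}(U_n\le R)\le4\eta+(1-p_0)^{k/2}$. □

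PROOF OF THEOREM 4.1. Fix a large integer $K$ and let $n\to\infty$. Choose $W$ with $\hat{\mathbb P}(U_{Kn}<W)\le1/K\le\hat{\mathbb P}(U_{Kn}\le W)$. Then $W\to\infty$ by Lemma 4.3, and $W=O(\sqrt n)$ by (4.3). Put

$$G(z)=\max_{j\ge0}\,[2S(z,z+(n,j))-(\theta_1+\theta_2)j],\qquad \zeta(z)=\max_{0\le h\le\lceil W\rceil}[G(z+he_2)-G(z)].$$

The function $G$ is 2-Lipschitz in $z_2$. The variable $\zeta(z)$ depends only on the $n$ letters of $X$ and the $Cn$ letters of $Y$ which follow $z$.

1\. *Comparison of $G$ with the cost.* For $l<K$ and $\lambda'\in\lambda+(W/K)\{-K,\ldots,K\}$, let $z,z'$ be the points of the line of level $\lambda'$ in columns $ln$ and $(l+1)n$. By (4.1), with probability tending to one, all these points satisfy

$$|H_a(z,z+he_2)-\theta_ah|\le K^{-2}(W+|h|)\qquad\text{for all }h.$$

For $V=V(z+he_2,z'+h'e_2)$, (4.2) then gives $|h'|\le C(|h|+V+W)$. Let $V(h)$ be the minimum of $V$ over $h'$, and let $\Gamma=(H_1+H_2)(z,z')-(\theta_1+\theta_2)(z_2'-z_2)$. Replacing the vertical increments of $H_a$ by their means, we obtain

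$$\tfrac12V(h)-CK^{-2}(W+|h|)\le\Gamma-G(z+he_2)\le2V(h)+CK^{-2}(W+|h|).\tag{4.4}$$

The minimum defining $U'=U(ln,n,\lambda')$ is attained at an offset $|h|\le C(U'+W/K)$. So (4.4) and the Lipschitz bound give

$$\zeta(z)\le C(U'+W/K).\tag{4.5}$$

2\. *The variable $\zeta$ is small.* Let $\lambda_l$ be the value of $D$ where the geodesic realizing $U_{Kn}$ reaches column $ln$, and let $V_l$ be the cost of its $l$th block. Then

$$|\lambda_0-\lambda|+\sum_lV_l=U_{Kn},\qquad|\lambda_{l+1}-\lambda_l|\le V_l,\qquad U(ln,n,\lambda')\le|\lambda_l-\lambda'|+V_l.\tag{4.6}$$

Let $1\le r\le K$ and suppose $U_{Kn}\le W$. Some $r$ consecutive blocks have total cost at most $2rW/K$. By (4.5) and (4.6), for one of the levels $\lambda'$ we have $\zeta\le C_1rW/K$ at the $r$ corresponding points of that level line.

There are at most $CK^2$ choices of blocks and level. With probability tending to one, each of the level lines rises by at least $\rho n/2$ per block. Points $C_2$ blocks apart then use disjoint letters, which are fresh given the past. Therefore

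$$\frac1{2K}\le CK^2\,\mathbb P\big(\zeta(0)\le C_1rW/K\big)^{\lfloor r/C_2\rfloor}.$$

Hence $\mathbb P(\zeta(0)>C_1rW/K)\le C(\log K)/r$. Since $0\le\zeta\le4W$, we get $\mathbb E\zeta(0)\le CW(\log K)^2/K$.

The increment of $G$ over a vertical distance $\lceil W\rceil$ has mean zero, so its $L^1$ norm is at most $2\mathbb E\zeta(0)$. By the maximal ergodic inequality, at a given point $z$ of a level line and outside an event of probability $CK^{-0.1}$,

$$G(z+he_2)-G(z)\le K^{-0.8}(W+|h|)\qquad\text{for all }h\in\mathbb Z.\tag{4.7}$$

3\. *Conclusion.* Take $\lambda'=\lambda$ and choose $l$ uniformly at random. Outside an event of probability $CK^{-0.1}$, we have (4.4), (4.7), $U_{Kn}\ge W$ and $V_l\le K^{-0.8}U_{Kn}$. The geodesic reaches column $ln$ at an offset $|h|\le CU_{Kn}$. Applying (4.4) at this $h$ and at $0$ gives

$$U(ln,n,\lambda)\le1+V(0)\le CK^{-0.8}U_{Kn}.$$

By (4.6), $U(ln,n,\lambda)\le U_{Kn}$ always, and $U(ln,n,\lambda)$ has the law of $U_n$. Thus, if $K$ is large enough, for all large $n$,

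$$\hat{\mathbb E}\log(1+U_{Kn})\ge\hat{\mathbb E}\log(1+U_n)+0.7\log K.$$

Iterating this contradicts (4.3). □

**5. The effect of an insertion.** From now on fix $\xi>0$, let $(g,\theta)=\nabla\gamma(\xi,1)$, and assume

$$g>0,\qquad\theta>0.\tag{5.1}$$

This says that lengthening either word increases the limiting score. It is automatic when $\xi=1$, $\mu=\nu$ and $s$ is symmetric, since then $g=\theta=\gamma(1,1)/2$. Put

$$\bar S(x,y)=S(x,y)-g|x|-\theta|y|,\qquad u(v)=gv_1+\theta v_2-\gamma(v),\qquad u(\tau)=u(\tau,1),$$

$$\mathcal D(h)=\{\tau\ge0:u(\tau)\le h\},\qquad\delta_n=|\mathcal D(n^{-1/2})|,\qquad w_n=n\delta_n.$$

For small $h$, the interval $\mathcal D(h)$ lies in a fixed compact subset of $(0,\infty)$, by (5.1). Convexity gives $|\mathcal D(th)|\le t|\mathcal D(h)|$ for $t\ge1$. In particular, $w_n/\sqrt n$ is nondecreasing and $w_n/n$ is nonincreasing.

Call a sequence of lengths $(M_N,N)$ *admissible* if $N\to\infty$ and $u(M_N/N)\to0$. Choose an integer $M$ uniformly in $[M_N,M_N+N^{1/4}]$, and then an integer $i$ uniformly in $[0,M]$.

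DEFINITION 5.1. The *insertion function* is

$$F(x)=\bar S(X_{(0,i]}\,x\,X_{(i,M]},Y_{(0,N]})-\bar S(X_{(0,M]},Y_{(0,N]}).$$

It vanishes at $\varnothing$ and changes by at most 1 under each edit, so it lies in a compact space for pointwise convergence. Let $\mathbf P$ be a subsequential limit of its law. The law of $(i,M-i)$ is asymptotically invariant under fixed translations. Hence $\mathbf P$ is invariant under

$$F\mapsto F(a\,\cdot)-F(a)\qquad\text{and}\qquad F\mapsto F(\cdot\,a)-F(a),\tag{5.2}$$

where $a$ is an independent letter of law $\mu$.

Let $Z$ be an independent copy of $X$. Put $F_m=F(Z_{(0,m]})$, and $\bar F_m=\mathbb E_xF(x)$ with $|x|=m$. Under $\mathbf P$ the process $F_m$ has stationary increments. The estimates in Section 5.1 hold for large $N$. We use them under $\mathbf P$ only through consequences which are closed conditions on $(F,Z)$.

5.1. *A typical block of a geodesic.* Insert $Z_{(0,\ell]}$ and select a geodesic by a rule which depends only on the two resulting words. Let $y$ be the part of $Y$ that it uses between reaching columns $i$ and $i+\ell$. Put $j=|y|$ and $\Sigma=\bar S(Z_{(0,\ell]},y)$. Keeping the rest of the geodesic shows that

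$$F(x)\ge F_\ell-\Sigma+\bar S(x,y)\qquad\text{for every word }x.\tag{5.3}$$

LEMMA 5.2. *Let $t_0\le t\le c\sqrt\ell$, where $t_0$ is a large constant. For large $N$, outside an event of probability $Ct^{-3/2}$, we have $c\ell\le j\le C\ell$, and there is $\tau\in\mathcal D(t/\sqrt\ell)$ with*

$$|\ell-\tau j|\le w_\ell/t^2,\qquad\Sigma\le-ju(\tau)+C\sqrt{\ell\log t}.$$

PROOF. The extended word is i.i.d. and independent of $i$. It therefore suffices to cut the geodesic at the columns of one residue class modulo $\ell$, and to bound the fraction of exceptional blocks.

Let $\mathcal D(\ell^{-1/2})=[\tau_-,\tau_+]$, $p=t^{-4}\ell(\tau_-,1)$ and $q=t^{-4}\ell(\tau_+,1)$. For a piece of the geodesic from $z$ to $z'$, write $\hat v=z'^+-z^-$. By convexity,

$$|\hat v|_{pq}\le Ct^4\big(\hat v_2/\ell+u(\hat v)/\sqrt\ell\big).$$

Put $k=\lceil t^{-3/2}N/\ell\rceil$. Select any $k$ blocks and cut the geodesic at their ends, obtaining at most $2k+1$ pieces. The *skeleton* is the list of rounded cut points. Let $\mathsf U$ be the sum of $u(\hat v)$ over its pieces, and let $c_1$ be a small constant.

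For $r\ge0$, there are at most $(2^rt)^{Ck}$ skeletons with $\mathsf U/(c_1kt\sqrt\ell)\le2^{r+1}$. Consider one for which this ratio is also at least $2^r$. By (3.1) and Lemma 3.2, the best value of $\bar S$ among paths with this skeleton has mean at most $-\mathsf U+Ck\sqrt\ell\le-\mathsf U/2$. By (2.3), it exceeds $-\mathsf U/4$ with probability at most $2\exp(-c4^rk\sqrt t)$. The geodesic has $\bar S\ge-o(N)$ in probability, by admissibility. So, with probability tending to one, every selection has $\mathsf U<c_1kt\sqrt\ell$. In particular, fewer than $k$ blocks have $u(\hat v)\ge c_1t\sqrt\ell$. For the other blocks, $j$ and $\hat v_2$ are comparable to $\ell$.

Suppose $k$ of the other blocks have $\bar S+u(\hat v)>C_1\sqrt{\ell\log t}$. They determine one of $t^{Ck}$ skeletons. For a fixed skeleton, the largest sum of $\bar S+u(\hat v)$ over the selected blocks has mean at most $Ck\sqrt\ell$ and depends on at most $Ck\ell$ letters. For large $C_1$, (2.3) and a union bound exclude this with probability tending to one.

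For each remaining block take $\tau=\hat v_1/\hat v_2$. Then $\tau\in\mathcal D(t/\sqrt\ell)$ by the choice of $c_1$, and $u(\hat v)\ge ju(\tau)$. Since $\hat v-(\ell,j)\in[0,2]p+[0,2]q$, we also have $|\ell-\tau j|\le4t^{-4}\ell\,|\mathcal D(t/\sqrt\ell)|\le w_\ell/t^2$. □

When $c\ell\le j\le C\ell$, the word $y$ lies in a window $\hat y=Y_{(r\ell,r\ell+C'\ell]}$, where $r\ell$ is the last multiple of $\ell$ before $y$. Each window serves a bounded number of blocks in each residue class. Hence, for every set $\mathcal G$ of words,

$$\mathbb P(c\ell\le j\le C\ell,\ \hat y\in\mathcal G)\le C\,\mathbb P(Y_{(0,C'\ell]}\in\mathcal G).\tag{5.4}$$

Let $f(m,y)=\mathbb E_x\bar S(x,y)$ with $|x|=m$, interpolated linearly in $m$. It is concave in $m$ and superadditive in $(m,y)$.

LEMMA 5.3. *Let $2\le t\le c\sqrt\ell$. With probability at least $1-t^{-2}$, every subword $y'$ of $Y_{(0,C'\ell]}$ satisfies*

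$$f(\tau|y'|,y')\ge-|y'|u(\tau)-C\sqrt{\ell\log t}\qquad\text{for all }\tau\in\mathcal D(t/\sqrt\ell).$$

PROOF. For fixed $\tau$, the quantity $-f(\tau|J|,Y_J)-|J|u(\tau)$ is subadditive in the interval $J$. By Theorem 3.1 its mean is at most $C\sqrt{|J|}$. Decomposing $J$ into dyadic intervals and using (2.3), we see that its supremum over $J$ has mean at most $C\sqrt\ell$. Apply (2.3) to this supremum at the endpoints of the intervals $\mathcal D(l/\sqrt\ell)$, $0\le l\le\lceil t\rceil$. Between consecutive endpoints $u$ varies by at most $\ell^{-1/2}$, so concavity of $f$ gives the claim for all $\tau$. □

Let $t\le t'\le c\sqrt\ell$. Combining the two lemmas with (5.3) and (5.4), we obtain, outside an event of probability $Ct^{-3/2}$,

$$\bar F_m\ge F_\ell-j\,[u(m/j)-u(\tau)]-C\sqrt{\ell\log t'}\qquad\text{whenever }m/j\in\mathcal D(t'/\sqrt\ell).\tag{5.5}$$

For each given $m$, we may replace $\bar F_m$ by $F_m$ by discarding a further event of probability $2t^{-2}$.

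5.2. *Additivity.* Let $P_1,P_2$ be the two commuting Markov operators on $L^2(\mathbf P)$ defined by (5.2). Let $\mathcal I$ be the $\sigma$-field of events invariant under both.

LEMMA 5.4. *Under $\mathbf P$, $F_m/m\to0$ almost surely, and $\mathbf E[F_m\mid\mathcal I]=0$ for every $m$.*

PROOF. The limit $g'$ of $F_m/m$ exists by the ergodic theorem. Use (5.5) with $t=\log\ell$, $t'=c\sqrt\ell$ and $m=\lfloor(1\pm\varepsilon)\ell\rfloor$. As $\ell\to\infty$, $\tau$ approaches the zero set of $u$, and $m/j=(1\pm\varepsilon)\tau+o(1)$. By Theorem 4.1, $u'$ is continuous and vanishes on that set. So $\pm\varepsilon g'\ge-o(\varepsilon)$, and $g'=0$. The increments of $F_m$ remain stationary given $\mathcal I$, which proves the second claim. □

Define $\phi^F(x)=\mathbf E[F(x)\mid\mathcal I]$. By (5.2) and Lemma 5.4, $\phi^F\in\mathcal H$.

PROPOSITION 5.5. *For words $x$ of length $n$, $\mathbf E\operatorname{Var}_x[F(x)-\phi^F(x)]=o(n)$.*

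PROOF. For $|x|=r$ put $G_x(F)=F(x)-\bar F_r$. We claim that

$$P_1^LP_2^LG_x\to\phi^F(x)\qquad\text{in }L^2(\mathbf P)\text{ as }L\to\infty.\tag{5.6}$$

The function $x'\mapsto\mathbb E_aF(x'a)-F(x')$ on words of length $kr$ is bounded by 1. Its centered conditional expectations given each of the $k$ consecutive blocks of length $r$ are orthogonal. Each has the form $P_1^lP_2^{l'}(P_2-I)G_x$ with $l,l'\le kr$. Since the operators are contractions, $\mathbb E_x\|P_1^LP_2^L(P_2-I)G_x\|_2^2\le1/k$ for $L\ge kr$. The same holds with $P_1-I$. We may therefore replace $G_x$ in (5.6) by any of its Cesàro averages under $P_1$ and $P_2$. The mean ergodic theorem gives (5.6).

Apply Lemma 2.4 to $F-\phi^F$. For each $i$, write $\phi^F$ as its value on the block $(i,i+r]$ plus a remainder. The remainder contributes to the inner sum only through sets of diameter greater than $L$, so its contribution vanishes as $L\to\infty$. By stationarity, the contribution of $F$ minus the block term is $\mathbb E_x\|P_1^LP_2^LG_x-\phi^F(x)\|_2^2$, except for $O(L+r)$ values of $i$. This tends to zero by (5.6). □

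**6. Uniqueness of the additive functional.** Call $\phi\in\mathcal H$ a *response* if it lies in the support of the law of $\phi^F$, for some admissible sequence and some limit $\mathbf P$.

THEOREM 6.1. *There is exactly one response.*

6.1. *Choice of scales.* We have no information on the curvature of $\gamma$, so we distinguish two cases. In each we select an infinite set $\mathscr N$ of scales which depends only on $u$.

In the *flat case*, $n^{1/5}\delta_n\to\infty$. We let $\mathscr N$ consist of those $n$ for which $w_m\ge(m/n)^{4/5}w_n$ for all $m\ge n$.

Otherwise we are in the *curved case*, and $a_n=n^{1/10}\delta_n$ has lower limit zero. We choose $\mathscr N$ so that, for every power of two $K$,

$$\delta_{Kn}\le K^{-1/10}\delta_n\qquad\text{for all large }n\in\mathscr N.\tag{6.1}$$

If this were impossible, there would be a $K_0$ such that every large $n$ has $a_{Kn}>a_n$ for some $K\le K_0$. Since $a_n$ changes by a bounded factor between $n$ and $K_0n$, it would be bounded away from zero.

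LEMMA 6.2. *Let $n\in\mathscr N$ be large.*

1. *In the flat case, if $\rho=d/w_n\ge1$, then*
$$\mathbf E\min\{1,|F_d|/(\rho\sqrt n)\}\le C\rho^{-1/10}.$$
2. *In the curved case, fix $A\ge1$, $\varepsilon>0$ and a sufficiently large power of two $K$, and put $\ell=Kn$. If $\tau_1\in\mathcal D(A/\sqrt n)$, $|\tau_1-\xi|\ge\varepsilon\delta_n$ and $m=\lfloor\tau_1\ell/\xi\rfloor$, then*
$$\mathbf E\,(F_\ell-F_m-CAK\sqrt n)_+\le C\sqrt{\ell\log K}.$$

PROOF. 1. We may assume that $\rho$ is large. Let $R=\lceil\rho^{1/10}\rceil$, and let $\ell$ be minimal with $w_\ell\ge C_1Rd$, where $C_1$ is a large constant. Then $n\rho\le\ell\le Cn(R\rho)^{5/4}$.

Apply (5.5) with $t=t'=R^2$. The interval $j\mathcal D(t/\sqrt\ell)$ has length at least $4Rd$, and it contains $\tau j$, which is within $d$ of $\ell$. So it contains $[\ell+d,\ell+Rd]$ or $[\ell-Rd,\ell-d]$. On this interval the loss in (5.5) is at most $CR^2\sqrt\ell$, which is less than $\rho\sqrt n/R$.

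Call $r$ a *peak* if $F_{rd}$ exceeds both $F_{r'd}$ and $F_{r''d}$ by more than $\rho\sqrt n/R$, for some $r-R\le r'<r<r''\le r+R$. By the preceding paragraph and stationarity, a given index is a peak with probability at most $CR^{-3}$.

Let $x_r=(F_{rd}-F_{(r-1)d})/(\rho\sqrt n)$. Call $r$ a *turn* if $x_r$ and $x_{r+1}$ have opposite signs and both exceed $1/R$ in modulus. A turn from positive to negative is a peak. Between two turns from negative to positive at distance at most $R$, there is a peak. So $R$ consecutive indices contain at most one turn unless they contain a peak. By stationarity, a turn has probability at most $C/R$.

Let $a(d)=\mathbf E\min(1,|x_1|)$. For real $x,x'$,

$$\min\Big(1,\frac{|x+x'|}2\Big)\ge\frac{\min(1,|x|)+\min(1,|x'|)}2-\min(1,|x|,|x'|)\,\mathbb 1\{xx'<0\}.$$

Hence $a(d)\le a(2d)+C\rho^{-1/10}$. Iterate this, using that $a(2^kd)\to0$ by Lemma 5.4.

2\. Put $d=m-\ell$ and $\eta=|\tau_1-\xi|$. We treat $\tau_1>\xi$; the other case is symmetric. By (6.1), $\delta_\ell\le\eta/4$ and $d\ge2w_\ell$.

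For $k\ge k_0$, with $k_0$ a large constant, apply Lemma 5.2 at length $k\ell$ with $t=\sqrt k$. Then $\tau\in\mathcal D(\ell^{-1/2})$ and $|k\ell-\tau j|\le w_\ell$. So $\tau'=(k\ell+d)/j$ satisfies

$$\tau\le\tau'\le\tau+2d/j\le\xi+\eta/2.$$

To the left of $\xi+\eta/2$, convexity gives $u'\le2A/(\eta\sqrt n)$. Therefore $j[u(\tau')-u(\tau)]\le CAK\sqrt n$. Now (5.5), with $t'=C(\sqrt k+A\sqrt K)$, and stationarity give

$$\mathbf P\big(F_\ell-F_m>CAK\sqrt n+C\sqrt{k\ell\log(kK)}\big)\le Ck^{-3/4}.$$

Summing over dyadic $k$ proves the claim. □

6.2. *Every response gives an upper bound.* Let $\phi$ be a response. Fix $A\ge1$ and put $\lambda=A/\sqrt n$. For $|y|=n$ define

$$Q(y)=\max_{m:\ m/n\in\mathcal D(A/\sqrt n)}\ \frac1\lambda\log\mathbb E_x\,e^{\lambda(\bar S(x,y)-\phi(x))},\qquad|x|=m.\tag{6.2}$$

This function changes by at most 1 when a letter of $y$ is changed.

PROPOSITION 6.3. $\limsup_{n\in\mathscr N}\mathbb EQ(Y_{(0,n]})/\sqrt n\le0$.

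PROOF. Suppose $\mathbb EQ\ge\kappa\sqrt n$ along a subsequence, with $\kappa>0$. Choose $\varepsilon$ small in terms of $\kappa$ and $A$. For a limit law $\mathbf P$ belonging to $\phi$, the invariant event $\mathcal E=\{\|\phi^F-\phi\|^2<\varepsilon\}$ has positive probability.

Let $\ell=Kn$, with $K$ a power of two. Below, "with high probability" refers to the limits $N\to\infty$, $n\to\infty$, $K\to\infty$, in this order. Put

$$\Lambda_m=\frac1\lambda\log\mathbb E_x\,e^{\lambda(F(x)-\phi(x))},\qquad|x|=m.$$

1\. *Upper bound on $\Lambda_m$.* Let $m\le C\ell$ be deterministic. For fixed $K$, the variable $\lambda(F(x)-\bar F_m-\phi(x))$ has bounded exponential moments of all orders, by (2.3). By Proposition 5.5 it is close in $L^2$ to $\lambda(\phi^F-\phi)(x)$. Given $F$, the latter is asymptotically normal with variance $\lambda^2m\|\phi^F-\phi\|^2$. Also $F_m-\bar F_m$ has order $\sqrt{Kn}$. So on $\mathcal E$, with high probability,

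$$\Lambda_m\le F_m+CA\varepsilon K\sqrt n.\tag{6.3}$$

2\. *Lower bound on $\Lambda_m$.* Use Lemma 5.2 with $t=K^{1/20}$ and Lemma 5.3 with $t=\sqrt K$. Let $K'=\lfloor c_0K\rfloor$, with $c_0$ so small that $(K'+1)n\le\frac12\min(j,\ell/\xi)$. Write $y=y'y_1\cdots y_{K'}y''$, where the $y_k$ are consecutive blocks of the form $Y_{(rn,(r+1)n]}$.

Let $m_k$ be the smallest maximizer in (6.2) for $y_k$, and let $\bar m$ be the mean of this maximizer for a random word. By (5.4) and Kolmogorov's maximal inequality, with high probability,

$$\sum_kQ(y_k)\ge\tfrac12\kappa K'\sqrt n,\qquad\sum_km_k=K'\bar m+o(Kw_n).\tag{6.4}$$

Call $m$ *suitable* if

$$\tau_*:=\frac{m-\sum_km_k}{j-K'n}\in\mathcal D(\varepsilon/\sqrt n).$$

For such $m$, cut a word of length $m$ as $x=x'x_1\cdots x_{K'}x''$, with $|x_k|=m_k$ and $|x'|=\lfloor\tau_*|y'|\rfloor$. Replacing $\phi(x)$ by the sum of its values on these pieces changes $\Lambda_m$ by $o(\sqrt n)$, by Lemma 2.3 and (2.3). Now use (5.3), superadditivity and independence of the pieces, and apply Jensen's inequality to $x'$ and $x''$. This gives

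$$\Lambda_m\ge F_\ell-\Sigma+\sum_kQ(y_k)+f(|x'|,y')+f(|x''|,y'')-o(\sqrt n).$$

Thus, with high probability, every suitable $m$ satisfies

$$\Lambda_m\ge F_\ell+\tfrac12\kappa K'\sqrt n-C\varepsilon K\sqrt n.\tag{6.5}$$

For small $\varepsilon$, (6.3) and (6.5) together imply

$$F_m-F_\ell\ge\tfrac14\kappa K'\sqrt n.\tag{6.6}$$

3\. *The flat case.* By Lemma 5.2, $|\ell-\xi j|\le CKw_n$. The suitable $m$ therefore fill an interval of length at least $c\varepsilon Kw_n$, within distance $CAKw_n$ of $\ell$. This interval contains one of the points $\ell+rd$, where $d=\lfloor c\varepsilon Kw_n\rfloor$ and $|r|\le CA/\varepsilon$. The number of these points does not depend on $K$. So on $\mathcal E$, with high probability, (6.6) holds at one of them. But by Lemma 6.2(1), each of them has $F_{\ell+rd}-F_\ell=o(K\sqrt n)$ in probability. This is a contradiction.

4\. *The curved case.* By Lemma 5.2 and (6.1), $|\ell-\xi j|\le CK^{1/20}w_\ell=o(Kw_n)$. Put $b=\xi K'/K\le1/2$. Choose $\tau_0$ in the middle half of $\mathcal D(\varepsilon/\sqrt n)$ such that

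$$\tau_1=b\,\bar m/n+(1-b)\tau_0$$

satisfies $|\tau_1-\xi|\ge\varepsilon\delta_n/8$. This is possible because $\tau_1$ ranges over an interval of length at least $\varepsilon\delta_n/4$. Note that $\tau_1\in\mathcal D(A/\sqrt n)$.

For the deterministic length $m=\lfloor\tau_1\ell/\xi\rfloor$, (6.4) gives $\tau_*=\tau_0+o(\delta_n)$. So $m$ is suitable with high probability, and (6.6) holds on $\mathcal E$ with high probability. By Lemma 6.2(2), the exceptional event contributes at least $-o(K\sqrt n)$ to $\mathbf E[F_m-F_\ell;\mathcal E]$. This expectation is therefore positive for large $K$ and $n$, which contradicts Lemma 5.4. □

6.3. *Comparison of two responses.* The truncated variation of a function $h$ is

$$TV^\varepsilon(h)=\sup\sum_i\big(|h(t_{i+1})-h(t_i)|-\varepsilon\big)_+,$$

where the supremum is over partitions. It is invariant under increasing time changes. Adding a function of finite variation changes it by at most that variation. For a continuous semimartingale $\mathsf B$, almost surely $\varepsilon\,TV^\varepsilon(\mathsf B|_{[0,t]})\to\langle\mathsf B\rangle_t$ as $\varepsilon\to0$, locally uniformly in $t$ ([14], Theorem 1).

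PROOF OF THEOREM 6.1. Suppose $\phi^1\ne\phi^2$ are responses. Apply Lemma 3.3 with $L(v)=gv_1+\theta v_2$, $T(v)=v_2$ and $e=(\xi,1)$. Fix a large $k$, and let $A=k^C$ dominate the bounds in statement 2 of that lemma. Then take $n\in\mathscr N$ large.

The $l$th rounded block uses a deterministic interval of $n$ letters of $Y$. For $a=1,2$, let $Q_l^a$ be the value of (6.2) for $\phi^a$ on this interval, minus its mean. Put $\Phi^a(t)=\phi^a(X_{(-n,t]})$, and let $t_l$ be the first coordinate of $z_l^-$. Define

$$V_l^a=\Phi^a(t_{l+1})-\Phi^a(t_l)+Q_l^a-\bar S(z_l,z_{l+1}).$$

Statement 2 leaves $k^C$ possible rounded blocks $(x,y)$, and all have $|x|/n\in\mathcal D(A/\sqrt n)$. With probability at least $0.9$, the following hold for all of them.

- By Markov's inequality and Proposition 6.3, $\bar S(x,y)\le\phi^a(x)+Q_l^a+C\sqrt n(\log k)/A$.
- By Lemma 2.3, $\phi^a(x)$ equals the corresponding increment of $\Phi^a$ up to $o(\sqrt n)$.
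- By Azuma's inequality, moving the right endpoint from $z^+$ to $z^-$ changes $\Phi^a$ by at most $C\sqrt{n\log k}/k$.

Together with statement 3, these give $V_l^a\ge-C\sqrt n(\log k)/k$ for all $l$.

On the other hand, the increments of $\Phi^a$ telescope, and the $Q_l^a$ are centered and 1-dependent with variance at most $n$. By statement 1, $\sum_lV_l^a\le C\sqrt{kn}$ outside a further event of probability $0.1$. So $\sum_l|V_l^a|\le C\sqrt{kn}$. Subtracting the two values of $a$, we find that with probability at least $1/2$,

$$\sum_{l<k}\big|(\Phi^1-\Phi^2)(t_{l+1})-(\Phi^1-\Phi^2)(t_l)+Q_l^1-Q_l^2\big|\le C\sqrt{kn},\tag{6.7}$$

and $cn\le t_{l+1}-t_l\le Cn$ for all $l$.

Let $k\to\infty$, with $n=n(k)$ large. The process $(\Phi^1-\Phi^2)(tkn)/\sqrt{kn}$ converges to a Brownian motion $\mathsf B$ with variance $\|\phi^1-\phi^2\|^2>0$. The variables $Q^a_l/\sqrt n$ have bounded fourth moments. So, along a subsequence, $\sum_{l<tk}(Q_l^1-Q_l^2)/\sqrt{kn}$ converges to a possibly degenerate Brownian motion $\mathsf B'$. The two limits are independent, since one comes from $X$ and the other from $Y$.

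By (6.7) and the Arzelà–Ascoli theorem, with probability at least $1/2$ there is an increasing homeomorphism $\pi:[0,1]\to[0,\xi]$ such that $\mathsf B\circ\pi+\mathsf B'$ has finite variation. Comparing truncated variations gives $\langle\mathsf B\rangle_{\pi(t)}=\langle\mathsf B'\rangle_t$, so $\pi(t)=\xi t$. But $\mathsf B(\xi t)+\mathsf B'(t)$ is a nondegenerate Brownian motion and has infinite variation. □

**7. The limit theorem.** Let $\phi$ be the unique response. Thus $\phi(x)+g|x|$ is the limiting mean gain in score when $x$ is inserted at a random place in $X$. Let $\psi$ be the corresponding functional for $Y$.

THEOREM 7.1. *Assume (2.1) and (5.1). Let $v=(m,n)$, where $n\to\infty$ and $m/n\to\xi$. Then*

$$\mathbb E\big[S(v)-\gamma(v)-\phi(X_{(0,m]})-\psi(Y_{(0,n]})\big]^2=o(n).\tag{7.1}$$

*Consequently, with $\sigma^2=\xi\|\phi\|^2+\|\psi\|^2$:*

1. *$(S(v)-\gamma(v))/\sqrt n$ converges to $\mathcal N(0,\sigma^2)$ in law and with all moments;*
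2. *$\operatorname{Var}S(v)/n\to\sigma^2$;*
3. *$\mathbb ES(v)=\gamma(v)-o(\sqrt n)$.*

PROOF. We first show that, along every admissible sequence,

$$\operatorname{Var}\big[S(X_{(0,M_N]},Y_{(0,N]})-\phi(X_{(0,M_N]})-\psi(Y_{(0,N]})\big]=o(N).\tag{7.2}$$

Replacing $M_N$ by the random length $M$ causes an error $O(N^{1/4})$. We may pass to a subsequence along which the insertion function converges in law.

Apply Lemma 2.4 to $S-\phi$, regarded as a function of $X$ given $Y$ and $M$. As in the proof of Proposition 5.5, the upper limit of $q(r,L)$ is at most $2\,\mathbb E_x\|P_1^LP_2^LG_x-\phi(x)\|_2^2+o_L(1)$. This tends to zero by (5.6) and Theorem 6.1. So $\mathbb E\operatorname{Var}(S-\phi\mid Y)=o(N)$. Exchanging the sequences gives $\mathbb E\operatorname{Var}(S-\psi\mid X)=o(N)$. Since $X$ and $Y$ are independent, the variance in (7.2) is at most the sum of these two terms.

It remains to prove statement 3. Put $n_1=|v|$, and let $L$ and $b$ be given by (3.2). We have $L\ge\gamma$ and $L(v)-\gamma(v)\le b\le C\sqrt{n_1}$. By Theorem 4.1, the coefficients of $L$ converge to $(g,\theta)$.

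Fix $k$ and apply Lemma 3.3 with $T=|\cdot|$ and block length $n_1$. For each of the $k^C$ possible rounded blocks $(x,y)$, the lengths $(|x|,|y|)$ form an admissible sequence. By (7.2), all these blocks satisfy

$$S_L(x,y)\le-b+\phi(x)+\psi(y)+o(\sqrt{n_1})$$

with probability tending to one. As in the proof of Theorem 6.1, the values of $\phi$ and $\psi$ on the rounded blocks of the geodesic telescope, up to $C\sqrt{n_1}(\log k)/k$ per block. Their total is therefore at most $C\sqrt{kn_1}$, outside a further event of probability $0.1$. Statements 1 and 3 of Lemma 3.3 now give $kb\le C\sqrt{kn_1}+o(\sqrt{n_1})$. Since $k$ is arbitrary, $\gamma(v)-\mathbb ES(v)\le b=o(\sqrt n)$.

Statement 3 and (7.2) give (7.1). Lemma 2.3 gives convergence in law, and (2.3) gives convergence of moments. □

7.1. *Dependence on the letter frequencies.*

COROLLARY 7.2. *Let $\gamma_h$ be the value of $\gamma(\xi,1)$ for the letter distributions $\mu+h\dot\mu$ and $\nu+h\dot\nu$, where $\dot\mu$ and $\dot\nu$ have total mass zero. Then*

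$$\frac{d\gamma_h}{dh}\Big|_{h=0}=\xi\sum_a\dot\mu(a)\phi(a)+\sum_a\dot\nu(a)\psi(a).$$

*In particular, $\sigma>0$ if one such derivative is nonzero.*

PROOF. Call the right side $\gamma'$. Fix $t$, and take $n=\lceil t^2/h^2\rceil$ and $v=(\lfloor\xi n\rfloor,n)$. As $h\to0$, the density of the perturbed law of the two words stays bounded in $L^2$. By the Cauchy–Schwarz inequality, the remainder in (7.1) contributes $o(\sqrt n)$ to the perturbed mean. Likewise, the components of $\phi$ and $\psi$ of diameter greater than $r$ contribute $o_r(1)\sqrt n$. A fixed component indexed by $A$ has perturbed mean $O(|h|^{|A|})$. So the perturbed mean of $S(v)$ is $n\gamma_0+nh\gamma'+o(\sqrt n)$.

By Theorem 3.1, this mean also equals $n\gamma_h+O(\sqrt n)$, with a constant independent of $t$. Divide by $nh$, let $h\to0$, and then let $t\to\infty$. □

7.2. *Local alignment.* Let $\mu=\nu$, let $s$ be symmetric, and take $\xi=1$. The local score with gap penalty $\alpha$ is

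$$\mathcal M_n=\max_{0\le z\le z'\le(n,n)}\big[S(z,z')-\alpha|z'-z|\big].$$

The transition of [4] occurs at $\alpha_c=\gamma(1,1)/2$. For $\alpha>\alpha_c$ the score has order $\log n$, as in matching with shift.

COROLLARY 7.3.

1. *If $\alpha<\alpha_c$, then $(\mathcal M_n-2(\alpha_c-\alpha)n)/\sqrt n\Longrightarrow\mathcal N(0,\sigma^2)$.*
2. *If $\alpha=\alpha_c$ and $\sigma>0$, then $\log\mathcal M_n/\log n\to1/2$ in probability. More precisely, for every sequence $\varepsilon_n\to0$, the probability that $\varepsilon_n\sqrt n\le\mathcal M_n\le C\sqrt{n\log n}$ tends to one.*

PROOF. Put $a=\alpha_c-\alpha$ and $r=2n-|z'-z|$. Then $\mathcal M_n-2an=\max[\bar S(z,z')-ar]$.

Let $a>0$. Rounding the endpoints to a grid of mesh $\varepsilon\sqrt n$ causes an error $C\varepsilon\sqrt n$. For $l\ge1$, there are at most $(Cl/\varepsilon)^4$ grid choices with $r/\sqrt n\in[l,l+1]$. By (2.3), the choices with $r\ge R\sqrt n$ can be discarded outside an event whose probability vanishes as $R\to\infty$. For the finitely many others, (7.1) and Lemma 2.3 give $\bar S(z,z')\le\bar S(0,(n,n))+o(\sqrt n)$ in probability. So $\mathcal M_n-2an=\bar S(0,(n,n))+o(\sqrt n)$ in probability, and statement 1 follows.

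Let $a=0$. The upper bound follows from (2.3) and a union bound. For the lower bound, $\mathcal M_n$ is at least the largest value of $\bar S$ on $k$ disjoint diagonal blocks of side $\lfloor n/k\rfloor$. These values are independent, and by Theorem 7.1 they are asymptotically centered normal with positive variance on the scale $\sqrt n$. Hence $\limsup_n\mathbb P(\mathcal M_n<\varepsilon_n\sqrt n)\le2^{-k}$ for every $k$. □
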